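\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\usepackage[margin=28mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\tG}{\tilde G}
\newcommand{\td}{\tilde\partial}
\newcommand{\cj}[2]{{}^{#1}#2}
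\newcommand{\sy}[2]{\langle #1,#2\rangle}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}

\begin{document}

\title[Classifying representations of Fuchsian groups]{Classifying representations of Fuchsian groups in finite simple groups of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a cocompact, oriented Fuchsian group, of any genus, whose Euler characteristic is below an absolute constant, and let $G$ be a classical group of large rank over any finite field. We prove that almost every homomorphism $\Gamma\to G$ is determined, up to an automorphism of $\Gamma$, by the classes of the images of the elliptic generators and an invariant coming from the Schur multiplier. More generally, for almost all covers with a finite simple Galois group, the classification theorems of Conway--Parker and Dunfield--Thurston hold beyond a threshold which does not depend on the group. For $\SL_n(q)$, the large orbits correspond to the terms of the theta series of Larsen, Taylor, and Tiep.
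\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Pi$ be the free group on $x_1,y_1,\ldots,x_g,y_g,z_1,\ldots,z_r$, and put
$$\beta=[x_1,y_1]\cdots[x_g,y_g]z_1\cdots z_r.$$
By a Fuchsian group we mean the quotient $\Gamma$ of $\Pi$ by relations $\beta=z_1^{a_1}=\cdots=z_r^{a_r}=1$, where $a_i\ge2$ and
$$\chi(\Gamma)=2-2g-\sum_{i=1}^r\Bigl(1-\frac1{a_i}\Bigr)<0.$$
This paper is about the set $\Hom(\Gamma,G)$ when $\Gamma$ is fixed and $G$ is a large finite quasisimple group, above all a classical group of large rank.

One can ask to count the elements of this set, or to classify them. For either purpose one first fixes the \emph{local classes} $\bC=(C_1,\ldots,C_r)$ and considers
$$\Omega=\Omega_g(\bC)=\{\rho\in\Hom(\Pi,G)\mid \rho(\beta)=1,\ \rho(z_i)\in C_i\text{ for all }i\}.$$
The size of $\Omega$ is given by the formula of Frobenius and Hurwitz,
\begin{equation}\label{Hurwitz}
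|\Omega|=|G|^{2g-1}\prod_i|C_i|\sum_{\chi\in\Irr(G)}\chi(1)^{2-2g}\prod_i\frac{\chi(C_i)}{\chi(1)}.
\end{equation}
Liebeck and Shalev \cite{LS3} estimated this sum for $g\ge2$, and with Tiep \cite{LST} they obtained results in smaller genus. Larsen, Taylor, and Tiep \cite{LTT} showed that for all $\Gamma$ outside a finite list, and all large $q$ prime to the $a_i$, the asymptotics of $|\Hom(\Gamma,\GL_n(q))|$ in $n$ are governed by modular forms built from theta series.

The classification problem is to find the orbits on $\Omega$ of the pure mapping class group $\Mod$. This is the group of automorphisms of $\Pi$ which fix $\beta$ and send each $z_i$ to a conjugate of itself; it acts on $\Gamma$ by automorphisms. Its orbits on the surjective elements of $\Omega$ are the connected components of the Hurwitz space of $G$-covers of curves of genus $g$ with $r$ ordered branch points and local classes $\bC$.

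There is one standard invariant. Let $\tG$ be the universal central extension of $G$, with kernel $Z=H_2(G,\Z)$. Choose a class $\tilde C_i$ of $\tG$ above each $C_i$, let $Z_i=\{z\in Z\mid z\tilde C_i=\tilde C_i\}$, and put $Z_\bC=Z_1\cdots Z_r$. If $\tilde\rho\colon\Pi\to\tG$ lifts $\rho\in\Omega$ and $\tilde\rho(z_i)\in\tilde C_i$ for all $i$, then the image of $\tilde\rho(\beta)$ in $Z/Z_\bC$ depends only on the orbit of $\rho$. It is called the \emph{lifting invariant}.

\begin{question}
For fixed $\Gamma$ and large $G$, do the local classes and the lifting invariant determine the orbit of a homomorphism $\Gamma\to G$?
\end{question}

The classical results concern the opposite limit, in which $G$ is fixed. The lifting invariant classifies epimorphisms when $g=0$ and each class is repeated many times, by a theorem of Conway and Parker (see \cite{FV}). It does so when $r=0$ and $g$ is large by a theorem of Dunfield and Thurston \cite[\S6]{DT}, which rests on work of Livingston \cite{Li}. Common generalizations are in \cite{CLP,Sa}. In all of these results the threshold depends on $G$.

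For fixed genus, Lubotzky \cite{Lu} raised the problem as an analogue of Wiegold's conjecture on free groups. Funar and Lochak \cite{FL} then showed that every surface group of genus at least $2$ has infinitely many simple \emph{characteristic} quotients. So the answer for all epimorphisms is no, however large the genus, and the most one can hope for is an answer for almost all of them. For compact Lie groups, a statement of this kind is the ergodicity theorem of Goldman \cite{Go} and Pickrell--Xia \cite{PX}. For $\SL_2(p)$ and the one-holed torus, it is the giant orbit theorem of Bourgain, Gamburd, and Sarnak \cite{BGS}. We prove such a statement in unbounded rank, with no condition on the genus or the field.

\begin{theorema}\label{Main}
There is an absolute constant $K$ with the following property. Let $\Gamma$ be a Fuchsian group with $\chi(\Gamma)\le-K$, and let $G$ be a finite quasisimple classical group of rank $\ell$. Then $\Hom(\Gamma,G)$ has a subset of proportion $1-o(1)$ as $\ell\to\infty$, consisting of epimorphisms, in which two homomorphisms lie in the same $\Mod$-orbit if and only if they have the same local classes and the same lifting invariant. The term $o(1)$ is uniform in the field of definition of $G$.
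\end{theorema}

This is a consequence of a theorem about a single set $\Omega_g(\bC)$, in which the classes are arbitrary and may all be different. Let $\epsilon(C)$ be the largest $\epsilon\in[0,1]$ such that $|\chi(C)|\le\chi(1)^{1-\epsilon}$ for all $\chi\in\Irr(G)$. Define the \emph{weight} of $(g,\bC)$ to be
$$\kappa=2g+\epsilon(C_1)+\cdots+\epsilon(C_r).$$
Put $\Lambda=q\ell$ if $G$ is of Lie type, of rank $\ell$ over the field of $q$ elements, and $\Lambda=n$ if $G=\mathsf A_n$.

\begin{theorema}\label{Giant}
There is an absolute constant $K_0$ with the following property. Let $G$ be a finite quasisimple group of Lie type or an alternating group, and suppose that $|G|\ge K_0$ and $\kappa\ge K_0$. Then there are $\Mod$-orbits of epimorphisms in $\Omega_g(\bC)$, exactly one for each value in $Z/Z_\bC$ of the lifting invariant, whose union contains all but a proportion at most $\Lambda^{-\kappa/K_0}$ of $\Omega_g(\bC)$.
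\end{theorema}

For groups of Lie type, Larsen and Tiep \cite[Theorem A]{LT} proved that
\begin{equation}\label{LT}
\epsilon(C)\ge c_0\frac{\log|C|}{\log|G|}
\end{equation}
for an absolute constant $0<c_0\le1$. So Theorem~\ref{Giant} applies as soon as $|\Omega|\ge|G|^{K_0/c_0}$. In the language of covers, once the space of $G$-covers has degree at least a fixed power of $|G|$ over the moduli space of marked curves, almost all of that degree is carried by one component for each lifting invariant. We do not compute the constants, and the theorems do not cover small cases such as surfaces of genus $2$.

For $\SL_n(q)$ with $n\ge5$ the Schur multiplier is trivial, and Theorem~\ref{Main} gives a meaning to the individual terms of the theta series in \cite[\S4]{LTT}: each term of their product counts one orbit. Here is a quantitative form of this. For $q$ prime to $a$, let
$$\theta_{a,q,n}(z)=\sum_{(m_j)}\exp\Bigl(2\pi iz\sum_j\bigl(m_j-\tfrac na\bigr)^2\Bigr),$$
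summed over the integer vectors $(m_j)_{j\in\Z/a\Z}$ with $\sum_j m_j=n$, $m_{qj}=m_j$, and $\sum_j jm_j\equiv0\pmod a$. This series depends only on $a$, on $q$ modulo $a$, and on $n$ modulo $2a$.

\begin{theorema}\label{Theta}
Suppose that $\chi(\Gamma)\le-K$, fix $q$ prime to $a_1\cdots a_r$, and put $z=\frac{i\log q}{2\pi}$. As $n\to\infty$, the probability that two independent random homomorphisms $\Gamma\to\SL_n(q)$ lie in the same $\Mod$-orbit is
$$\prod_{j=1}^r\frac{\theta_{a_j,q,n}(2z)}{\theta_{a_j,q,n}(z)^2}+o(1).$$
\end{theorema}

The proof of Theorem~\ref{Giant} has three parts. In Section~\ref{sec:inv} we use the estimates of Section~\ref{sec:char} to show that a bounded amount of random monodromy allows any other part of a representation to be conjugated at will. As in \cite{Go,BGS}, the moves are powers of Dehn twists. As in work on diameters \cite{BBS,EJ}, we arrange for such a power to be an element of small support. In Section~\ref{sec:rel} we deduce that every short relation among commutators in $\tG$ has a derivation using only boundedly many commutators at a time. This replaces the stabilization arguments which make the classical thresholds depend on $G$. In Section~\ref{sec:class} we carry out these derivations inside a representation.

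We write $\cj hx=hxh^{-1}$ and $[a,b]=aba^{-1}b^{-1}$. A tilde denotes a lift to $\tG$, and $\mu(A)=|A|/|G|$ for $A\subseteq G$.

\section{Some character estimates}\label{sec:char}

From now on $G$ is as in Theorem~\ref{Giant}, and $|G|$ exceeds a suitable absolute constant. In the Lie type case, $G$ is therefore a central quotient of $\cG^F$, where $\cG$ is simple and simply connected of rank $\ell$. We take $q$ to be the absolute value of the eigenvalues of $F$ on the character group. Put $Q=q^\ell$ in this case, and $Q=n$ for $\mathsf A_n$. Then $\Lambda\le Q$ and $\log|G|\le\Lambda^3$. The letters $c$ and $B$ denote positive absolute constants which may change from line to line.

By \cite{LaSe} and \cite{LS2,LS3,LS4} respectively,
\begin{equation}\label{degrees}
\chi(1)\ge Q^c\ \text{ for }1\ne\chi\in\Irr(G),\qquad\quad \sum_{\chi\in\Irr(G)}\chi(1)^{-3/2}\le2.
\end{equation}

\begin{lem}\label{uniform}
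There is an absolute $c_1>0$ with the following property. Suppose that $(g,\bC)$ has weight at least $4$, and choose $\rho(x_j),\rho(y_j)\in G$ and $\rho(z_i)\in C_i$ uniformly and independently. Then for every $x\in G$,
\begin{equation}\label{almost}
\bigl||G|\Pr(\rho(\beta)=x)-1\bigr|\le Q^{-c_1}.
\end{equation}
\end{lem}

\begin{proof}
Apply \eqref{Hurwitz} with the class of $x^{-1}$ adjoined to $\bC$. The left side of \eqref{almost} is at most $\sum_{\chi\ne1}\chi(1)^{2-\kappa}\le\sum_{\chi\ne1}\chi(1)^{-2}$. Now use \eqref{degrees}.
\end{proof}

For a nonempty normal subset $Y\subseteq G$ and an integer $M\ge1$, put
$$\lambda(Y,M)=\max_{1\ne\chi\in\Irr(G)}\Ex\Bigl|\frac{\chi(y^{k-l})}{\chi(1)}\Bigr|^2,$$
where $y\in Y$ and $k,l\in\{1,\ldots,M\}$ are uniform and independent. For $\tau\in G$, put $R(\tau)=\{y\in G\mid\tau\in\langle y\rangle\}$.

\begin{prop}\label{inputs}
There is an absolute $c_2>0$ such that the following statements hold.
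\begin{enumerate}[\rm(i)]
\item The classes $C$ with $\epsilon(C)<c_2$ cover a proportion at most $\Lambda^{-c_2}$ of $G$.
\item $\lambda(G,M)\le\Lambda^{-c_2}$ for some $M$.
\item $\lambda(Y,M)\le Q^{-c_2}$ for some $M$ and some normal subset $Y$ with $\mu(Y)\ge1/4$.
\item There is $\tau\in G$ such that $\mu(R(\tau))\ge Q^{-1/c_2}$ and, modulo the center, every element of $G$ is a product of at most $\Lambda^{1/c_2}$ conjugates of $\tau$.
\end{enumerate}
\end{prop}

\begin{proof}
By \cite[Theorem 1.1]{LS1}, every element of a finite simple group $S$ is a product of $O(\log|S|)$ elements of any nontrivial class. So the second condition in (iv) holds for every noncentral $\tau$. We also use \cite{BPS}: for any prime $p$, the proportion of elements of order prime to $p$ is at least $1/(2n)$ in $\mathsf A_n$, and in any simple classical group of dimension $n$.

\smallskip
(A) Let $G=\mathsf A_n$, and let $x\in G$ have at most $\sqrt n$ fixed points. By \cite[Theorem 1.3]{LaSh}, $|\chi(x)|\le\chi(1)^{3/4+o(1)}$ for all $\chi\in\Irr(\mathsf S_n)$. If $\chi$ splits on $G$, its constituents take the value $\chi(x)/2$ unless the cycle lengths of $x$ are distinct. In the latter case the centralizer of $x$ has order at most $n^{\sqrt{2n}}$, whereas $\chi(1)\ge2^{n/2}$, as one sees by filling the principal hooks of a self-conjugate diagram one at a time. Hence $\epsilon(x^G)\ge1/5$.

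For uniform $y\in G$, the expected number of fixed points of $y^k$ is at most $2k$. So if $1\le k\le M=\lfloor n^{1/4}\rfloor$, then $y^k$ has more than $\sqrt n$ fixed points with probability at most $2n^{-1/4}$. This proves (i), and it gives
$$\lambda(G,M)\le M^{-1}+2n^{-1/4}+(n-1)^{-2/5},$$
which proves (ii) and (iii). For (iv), let $\tau$ be a $3$-cycle. Then $R(\tau)$ contains $\tau s$ for every $s\in\mathsf A_{n-3}$ of order prime to $3$.

\smallskip
(B) Let $G$ be of Lie type. Our sets $Y$ will be stable under multiplication by the center, so we may assume that $G=\cG^F$. By \eqref{degrees}, $G$ has at most $2|G|^{3/4}$ classes. Those of size less than $|G|^{1/8}$ thus cover a proportion at most $2|G|^{-1/8}$ of $G$, and (i) follows from \eqref{LT}. Since $|G|\le q^{4\ell^2}$, the bounds \eqref{LT} and \eqref{degrees} also give
\begin{equation}\label{ratio}
|\chi(x)|/\chi(1)\le|x^G|^{-c/\ell}\qquad(\chi\ne1).
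\end{equation}
A noncentral class is larger than the smallest nontrivial character degree, so the right side is at most $q^{-c}$ for noncentral $x$.

We use the following fact \cite{Le,NP}. Up to conjugacy, the semisimple part of a uniform element of $G$ has the distribution of a uniform element $t$ of the finite maximal torus $T_w$, where $w$ is uniform in the Weyl group.

A maximal torus of $\cG$ has at most $(2k)^\ell$ elements with central $k$th power, and $|T_w|\ge(q-1)^\ell$. Taking $M=\lfloor\sqrt q\rfloor$, we obtain for large $q$
$$\lambda(G,M)\le M^{-1}+\frac{2M}{q-1}+q^{-c}.$$
This proves (ii) if $q\ge\ell$, and (iii) if $\ell<100$. If $\ell<100$, then (iv) holds for any noncentral $\tau$, because $|G|\le Q^{400}$.

\smallskip
(C) It remains to treat classical groups with $\ell\ge100$. For an integer $4\le e\le\ell/4$, put $M=\lfloor q^{e/2}\rfloor$, and let $Y_e$ be the set of $y\in G$ such that $|(y^k)^G|\ge q^{e\ell/2}$ for $1\le k\le M$. By \eqref{ratio},
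\begin{equation}\label{Ye}
\lambda(Y_e,M)\le M^{-1}+q^{-ce}.
\end{equation}
We claim that $\mu(Y_e)\ge1-4e/\ell-q^{-e}$.

Let $\xi_1,\ldots,\xi_m$ be the standard coordinates on a maximal torus, where $m=\ell+1$ in type $A$ and $m=\ell$ otherwise. Each $\xi_i/\xi_j$ with $i\ne j$ is a root. The element $w$ determines a uniform permutation of $\{1,\ldots,m\}$, whose cycle through $1$ has length $d\ge4e$ with probability at least $1-4e/\ell$. Fix such a $w$. Then $\xi=\xi_1(t)$ is uniform in a subgroup of index at most $q+1$ in a cyclic group of order $q^d\pm1$, so in a group of order at least $q^{4e-2}$. The coordinates of $t$ along the cycle are $\xi,\xi^{\pm q},\ldots,\xi^{\pm q^{d-1}}$.

The $k$th powers of the first $e+1$ of these coordinates are distinct unless $\xi^{k(q^j\pm1)}=1$ for some $1\le j\le e$. Over all $k\le M$, this excludes at most $4M^2q^e\le4q^{2e}$ values of $\xi$, a proportion at most $q^{-e}$. For every other value, at least $em$ roots are nontrivial on $t^k$, so the $p$-part of $|(t^k)^G|$ is at least $q^{em/2}$, where $p$ is the characteristic. The class of an element is at least as large as that of its semisimple part, so the claim follows.

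Taking $e=\lfloor\ell/8\rfloor$ proves (iii). Taking $e=\lfloor\sqrt\ell\rfloor$ gives $\lambda(G,M)\le1-\mu(Y_e)+\lambda(Y_e,M)\le\ell^{-c}$ for large $\ell$, which proves (ii) when $q<\ell$. Finally, let $\tau$ be a long root element. It centralizes a quasisimple classical subgroup $H$ of index at most $Q^B$, and $R(\tau)$ contains $\tau s$ for every $s\in H$ of order prime to $p$. This proves (iv).
\end{proof}

Call a class $C$ \emph{large} if $\epsilon(C)\ge c_2$, and put $t_0=\lceil4/c_2\rceil$. By Lemma~\ref{uniform}, any product of $t_0$ large classes is all of $G$.

\section{An asymptotic invariance principle}\label{sec:inv}

By a \emph{$G$-monoid} we mean a monoid $\cM$, an action of $G/\mathbf Z(G)$ on $\cM$ by automorphisms, and an equivariant homomorphism $\partial\colon\cM\to G$, such that
\begin{equation}\label{braid}
uv=\cj{\partial u}v\;u,\qquad\qquad\cj{\partial u}u=u
\end{equation}
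for all $u,v\in\cM$. By induction on length, it is enough to impose these identities on a $G$-stable generating set. Elements with $\partial u=1$ are central. In the main example, elements of $\cM$ represent orbits of representations of a surface with one boundary component, and $\partial$ is the boundary monodromy. The two identities then come from a half twist and a Dehn twist.

Random elements of $\cM$ will take finitely many values, and $\dist$ denotes the total variation distance between their laws. A random element $u$ is \emph{balanced} if its law is $G$-invariant and $\partial u$ is uniform in $G$. It is \emph{almost balanced} if its law is $G$-invariant and $\partial u$ satisfies the estimate \eqref{almost}. A product of independent balanced elements is balanced.

We say that a random element $U$ is \emph{$(\theta,\delta)$-flexible} if it has the law of $vw$, where $v,w$ are independent and balanced and have the following property: for every $A\subseteq G$ with $\mu(A)\ge\theta$, conditioning on $\partial w\in A$ changes the law of $vw$ by at most $\delta$. Any product of two independent balanced elements is $(1,0)$-flexible. The next lemma allows us to lower $\theta$.

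\begin{lem}\label{amplify}
Let $Y$ be a nonempty normal subset of $G$, and put $\lambda=\lambda(Y,M)$. Let $U_1,\ldots,U_N$ be $(\mu(Y),\delta)$-flexible, let $w_1,\ldots,w_N,p_0,\ldots,p_N$ be balanced, and suppose that all these elements are independent. Then for every $\theta>0$, the element
$$U=p_0\,(U_1w_1p_1)\cdots(U_Nw_Np_N)$$
is $\bigl(\theta,\,2N\delta+(\lambda^N/\theta)^{1/2}\bigr)$-flexible.
\end{lem}

\begin{proof}
Put $w=p_0w_1p_1\cdots w_Np_N$. Moving the $U_j$ to the left by \eqref{braid} gives $U=vw$. Here $v$ is a product of conjugates of the $U_j$, and the conjugating elements depend only on the $w_i$ and $p_i$. As the laws of the $U_j$ are invariant, $v$ is balanced and independent of $w$.

Write $U_j=v_j'v_j$ as in the definition of flexibility, and put $y_j=\partial(v_jw_j)$. Let $\mathcal Y$ be the event that $y_j\in Y$ for all $j$. Given all the $w_i$ and $p_i$, this event has probability $\mu(Y)^N$, and it imposes the independent conditions $\partial v_j\in Y(\partial w_j)^{-1}$. Conditioning on it therefore leaves the law of the $w_i,p_i$ unchanged, and changes the conditional law of $(U_1,\ldots,U_N)$ by at most $N\delta$. So it changes each of the two laws that we must compare by at most $N\delta$. We condition on $\mathcal Y$ from now on.

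The elements $y_j$, $b_j=\partial w_j$, and $e_j=\partial p_j$ are now independent. The $y_j$ are uniform in $Y$, and the others are uniform in $G$. For $\mathbf k\in\{1,\ldots,M\}^N$, consider the transformation which conjugates both $v_j$ and $w_j$ by $y_j^{k_j}$, for each $j$. It preserves the $y_j$. It preserves the probability measure, by independence and invariance. It preserves $U$, by the second identity in \eqref{braid} for $v_jw_j$. It takes $\partial w$ to
$$x(\mathbf k)=e_0\prod_{j=1}^N\bigl(\cj{y_j^{k_j}}b_j\cdot e_j\bigr).$$

Let $\mu(A)\ge\theta$ and put $f=1_A/\mu(A)-1$. For each $\mathbf k$, the law of $U$ given $\partial w\in A$ is the law of $U$ under the density $1+f(x(\mathbf k))$. Averaging over $\mathbf k$ and using the Cauchy--Schwarz inequality, we see that it suffices to prove
\begin{equation}\label{second}
\Ex\,f(x(\mathbf k))f(x(\mathbf l))\le\lambda^N/\theta
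\end{equation}
for independent uniform $\mathbf k,\mathbf l$.

Fix $\mathbf k$, $\mathbf l$, and the $y_j$, and put $d_j=y_j^{l_j-k_j}$. Let $\sigma_j$ and $\sigma_j'$ be the partial products of $x(\mathbf k)$ ending just before and just after the conjugate of $b_j$. Then $\sigma_1,\sigma_1',\ldots,\sigma_N,\sigma_N',x(\mathbf k)$ are independent and uniform, and
$$x(\mathbf l)=\eta\,x(\mathbf k),\qquad\eta=\prod_{j=1}^N\cj{\sigma_j}d_j\;\cj{\sigma_j'}d_j^{-1}.$$
Thus $\eta$ is independent of $x(\mathbf k)$ and has a conjugation-invariant law, with
$$\Ex\,\frac{\chi(\eta)}{\chi(1)}=\prod_j\Bigl|\frac{\chi(d_j)}{\chi(1)}\Bigr|^2.$$
After averaging over $\mathbf k$, $\mathbf l$, and the $y_j$, this number lies in $[0,\lambda^N]$ for every $\chi\ne1$. These numbers are the eigenvalues of convolution with the law of $\eta$ on functions of mean zero. Since $f$ has mean zero and $\Ex f^2\le1/\theta$, we obtain \eqref{second}.
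\end{proof}

\begin{theorem}\label{transport}
There are absolute constants $N_1$ and $c_3>0$ with the following property. Let $\cM$ be a $G$-monoid, and let $U$ be a product of $N_1$ independent almost balanced elements of $\cM$. Then for all $x_1,\ldots,x_m\in\cM$ and $h_1,\ldots,h_m\in G$,
$$\dist\bigl(Ux_1\cdots x_m,\ U\,\cj{h_1}x_1\cdots\cj{h_m}x_m\bigr)\le m\Lambda^{-c_3}.$$
\end{theorem}

\begin{proof}
We may change one factor at a time. By \eqref{braid}, a conjugate of that factor can be moved next to $U$, so we may assume that $m=1$. An almost balanced element $u$ becomes balanced when its law is reweighted by a suitable class function of $\partial u$, and this changes the law by $O(Q^{-c_1})$. So we may assume that the factors of $U$ are balanced.

Put $L=\Lambda^{1/c_2}$ and $\delta=1/(L\Lambda)$. Apply Lemma~\ref{amplify} with $Y=G$, taking each $U_j$ to be a product of two balanced elements. By Proposition~\ref{inputs}(ii), there is an absolute $N$ such that any product of $4N+1$ independent balanced elements is $(1/4,\delta)$-flexible. Apply the lemma again, with such products as the $U_j$ and with $Y$ from Proposition~\ref{inputs}(iii). Since $\Lambda\le Q$, there is an absolute $N'$ such that any product of $N_1=N'(4N+3)+1$ independent balanced elements is $(Q^{-1/c_2},\delta')$-flexible, where $\delta'=(2N'+1)\delta$.

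Write $U=vw$ accordingly. Let $\tau$ be any conjugate of the element in Proposition~\ref{inputs}(iv), let $x\in\cM$, and put $A=R(\tau)(\partial x)^{-1}$. If $\partial w\in A$, then $\tau$ is a power of $\partial(wx)$, and \eqref{braid} gives
$$vwx=v\,\cj\tau w\,\cj\tau x.$$
The law of $(v,\cj\tau w)$ given $\partial w\in A$ is the law of $(v,w)$ given $\partial w\in\cj\tau A$. Applying flexibility to $A$ and to $\cj\tau A$, we find that $\dist(Ux,U\,\cj\tau x)\le2\delta'$. Modulo the center, every $h\in G$ is a product of at most $L$ such elements $\tau$. Hence $\dist(Ux,U\,\cj hx)\le2L\delta'=O(1/\Lambda)$.
\end{proof}

\section{Relations among commutators}\label{sec:rel}

Consider symbols $\sy ab$ for $a,b\in G$. Let $G$ act by conjugating both entries, and put $\partial\sy ab=[a,b]$ and $s=\sy11$. Let $\cA$ be the $G$-monoid generated by these symbols, subject to \eqref{braid} for generators and to
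\begin{align}
\sy1b&=\sy a1=s,\label{A0}\\
\sy{aa'}b\,s&=\cj a{\sy{a'}b}\,\sy ab,\label{A1}\\
\sy a{bb'}\,s&=\sy ab\,\cj b{\sy a{b'}}.\label{A2}
\end{align}
The last two are the relations of the nonabelian tensor square \cite{BL}, padded with the central element $s$. Thus every defining relation preserves length and involves at most two adjacent letters. All the relations are respected by $\td\sy ab=[\tilde a,\tilde b]\in\tG$.

For words $u,v$ of length at most $N$, write $u\sim_Nv$ if $us^{N-|u|}=vs^{N-|v|}$ in $\cA$. This is an equivalence relation. It implies $u\sim_{N+1}v$, and also $xuy\sim_{N+|x|+|y|}xvy$. By \eqref{A0} and \eqref{A1}, $\cj a{\sy{a^{-1}}b}\sy ab=s^2$. So for every word $u$ there is a word $\bar u$ of the same length with $\bar uu=s^{2|u|}$.

The following lemma is essentially in \cite{BL}.

\begin{lem}\label{stable}
If $\td u=\td v$, then $u\sim_Nv$ for some $N$.
\end{lem}

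\begin{proof}
The quotient $D$ of $\cA$ by the relation $s=1$ is a group, and $\td\colon D\to\tG$ is onto. By \eqref{braid}, $D$ is a central extension of $G$, and $G$ acts on $D$ by inner automorphisms. In the abelianization of $D$, the symbol $\sy ab$ is therefore multiplicative in $a$, by \eqref{A1}. As $G$ is perfect, so is $D$. Hence $D$ is a perfect central extension of $\tG$, and $\td$ is an isomorphism. Since $s$ is central and the relations preserve length, the lemma follows.
\end{proof}

For short words we can bound $N$ independently of $G$.

\begin{prop}\label{width}
There are absolute constants $k$ and $N_0\ge2k$ with the following properties.
\begin{enumerate}[\rm(i)]
\item Every element of $\tG$ is $\td u$ for a word $u$ of length $k$.
\item If $u,v$ have length at most $2k$ and $\td u=\td v$, then $u\sim_{N_0}v$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $k=4N_1+1$, $m=2kt_0$, and $W=4N_1+m$.

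\smallskip
(A) We first show that every word $w$ of length $2k$ is $\sim_W$-equivalent to a word of length $k$.

Fix a large class $C$, so that $C^{t_0}=G$. By \eqref{A2}, $ws^{m-2k}=x_1\cdots x_m$, where each $x_i$ is a symbol whose second entry lies in $C$. If $b\in C$ and $a\in G$, then some conjugate of $x_i$ has second entry $\cj ab$, and so has the form $\cj a{\sy{a'}b}$. Using \eqref{A1} repeatedly from right to left, we find elements $h_i$ such that
$$\cj{h_1}x_1\cdots\cj{h_m}x_m=\sy ab\,s^{m-1}$$
for some $a,b$.

Let $U$ be a product of $2N_1$ independent uniform symbols. By Lemma~\ref{uniform}, it is a product of $N_1$ independent almost balanced elements. Since $m\Lambda^{-c_3}<1$, Theorem~\ref{transport} gives words $u,u'$ of length $2N_1$ with
$$u\,ws^{m-2k}=u'\sy ab\,s^{m-1}.$$
Multiplying on the left by $\bar u$ yields $w\sim_W\bar uu'\sy ab$, and the right side has length $k$.

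Statement (i) follows by induction, since commutators generate $\tG$. We may also assume in (ii) that $u$ and $v$ have length exactly $k$.

\smallskip
(B) We now use a balancing argument, similar in spirit to the logarithmic shelling of trees in \cite{GR}. For each pair of words $x,y$ of length $k$, choose a word $x*y$ of length $k$ with $xy\sim_Wx*y$. Make this choice so that $x*s^k=x$.

By Lemma~\ref{stable}, there is a least $d\ge1$ with $u\sim_{2^dk}v$. Given a word $z$ of length $2^dk$, cut it into $2^d$ blocks of length $k$ and place these at the leaves of a complete binary tree. Label each inner vertex by $x*y$, where $x,y$ are the labels of its children, and let $\phi(z)$ be the label of the root. If $z$ is $u$ followed by copies of $s$, then $\phi(z)=u$, and likewise for $v$.

Suppose that $z$ and $z'$ differ by one application of a defining relation. Then they agree outside two adjacent blocks. Starting with $\phi(z)$, replace labels by the products of the labels of their children, going down the two paths from the root to these blocks. We obtain a product $e(z)$ of at most $2d$ labels, and each replacement is a $\sim_{W+2dk}$-equivalence. The two blocks occur as adjacent factors of $e(z)$. Every other factor is the label of a vertex whose subtree contains neither block, so it is the same for $z$ and $z'$. Consequently $e(z)=e(z')$ in $\cA$, and $\phi(z)\sim_{W+2dk}\phi(z')$.

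The padded words $u$ and $v$ are joined by a sequence of such steps, so $u\sim_{W+2dk}v$ by transitivity. By minimality, either $d=1$ or $2^{d-1}k<W+2dk$. This bounds $d$ by an absolute constant.
\end{proof}

\section{Classifying Fuchsian group representations}\label{sec:class}

Fix $\bC$. Consider letters $H(a,b)$ for $a,b\in G$, and $P_i(z)$ for $1\le i\le r$ and $z\in C_i$. Let $G$ act by conjugating all entries, and put $\partial H(a,b)=[a,b]$ and $\partial P_i(z)=z$. Let $\cH$ be the $G$-monoid generated by these letters, subject to \eqref{braid} for generators and to
\begin{equation}\label{twists}
H(a,b)=H(a,ba),\qquad\quad y\,H(a,b)=\cj\gamma y\,H(\gamma a,b),\quad\text{where }\gamma=\partial y\cdot\cj ab.
\end{equation}
Here $y$ is any word. Taking $y$ empty gives $H(a,b)=H(ab,b)$, and hence
\begin{equation}\label{swap}
H(1,b)=H(b,b)=H(b,1).
\end{equation}

The \emph{type} of an element of $\cH$ records how many letters $H,P_1,\ldots,P_r$ it has. By \eqref{braid}, an element can be written with the kinds of letters in any order. To $\rho\in\Omega$ we attach
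$$[\rho]=\prod_{j=1}^gH(\rho(x_j),\rho(y_j))\prod_{i=1}^rP_i(\rho(z_i)).$$
We say that an element of this type has \emph{full type}. Every element of full type with trivial boundary $\partial$ is of the form $[\rho]$.

Sending $H(a,b)$ to $[\tilde a,\tilde b]$, and $P_i(z)$ to a lift of $z$ in $\tilde C_i$, defines an equivariant homomorphism $\td\colon\cH\to\tG/Z_\bC$. The lifting invariant of $\rho$ is $\td[\rho]$.

\begin{lem}\label{orbit}
If $[\rho]=[\rho']$, then $\rho$ and $\rho'$ lie in the same $\Mod$-orbit.
\end{lem}

\begin{proof}
Regard the entries of a word as free variables. Each defining relation is an invertible substitution. For the second relations in \eqref{braid} and \eqref{twists}, this is because the substitution fixes the element $\partial u$, respectively $\gamma$. Each substitution preserves the boundary word and replaces the entry of each $P_i$ by a conjugate. Composing the substitutions along a derivation of $[\rho]=[\rho']$ gives an element of $\Mod$.
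\end{proof}

For the same reason, the subgroup generated by the entries of a word depends only on its value in $\cH$.

\subsection{Storing commutators}

Call $E\in\cH$ a \emph{cell} if $\partial E=1$ and, for every $b\in G$, there is a factorization $E=uv$ with $\partial u=b$. Given such a factorization and $a\in G$, we call $\cj au\,v$ an \emph{$(a,b)$-state} of $E$. It has the same type as $E$, and its image under $\td$ is $[\tilde a,\tilde b]\,\td E$. Cells are central, and a product of cells is a cell. They will play the role which trivial handles play in \cite{Li,DT}, but they exist in genus zero as well.

\begin{lem}\label{cells}
Let $E_0,E,E'$ be cells, and let $x,x'$ be $(a,b)$-states of $E,E'$ respectively.
\begin{enumerate}[\rm(i)]
\item For all $h\in G$ we have $\cj hE=E$, and $E\,\cj hy=Ey$ whenever $\partial y=1$.
\item If $\partial y=b$, then $E_0\,xy=E_0E\,\cj ay$.
\item $E_0\,xE'=E_0E\,x'$.
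\item $E_0\,xH(1,b)=E_0E\,H(a,b)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), write $E=uv$ with $\partial u=h$, so that $\partial v=h^{-1}$. By \eqref{braid}, $h$ fixes both $u$ and $v$. If $\partial y=1$, then $y$ is central, so $Ey=uyv=\cj hy\,uv=E\,\cj hy$.

Now write $x=\cj au\,v$, where $E=uv$ and $\partial u=b$. In (ii) we have $\partial(vy)=1$, so (i) gives
$$E_0\,\cj au\,vy=E_0\,\cj au\,\cj a{(vy)}=E_0E\,\cj ay.$$
For (iii), write $x'=\cj au'\,v'$ with $E'=u'v'$, and apply (ii) with $y=u'$.

For (iv), write $E_0=u_0v_0$ with $\partial v_0=a$. Apply \eqref{twists} to $v_0v\,H(1,b)$. Here $\gamma=a$ and $\cj av_0=v_0$, so $E_0\,vH(1,b)=E_0\,\cj av\,H(a,b)$. Now multiply on the left by $\cj au$.
\end{proof}

A \emph{memory} is a sequence $\bE=(E_0,E_1,\ldots,E_{N_0+1})$ of cells. We write $\bE$ also for their product.

\begin{prop}\label{memory}
To each memory $\bE$ one can attach a map $V=V_\bE\colon\tG\to\cH$, whose values have the same type as $\bE$, such that $V(1)=\bE$ and the following statements hold for all $\xi\in\tG$.
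\begin{enumerate}[\rm(i)]
\item $\td V(\xi)=\xi\,\td\bE$.
\item $V_\bE(\xi)\,\bF=\bE\,V_\bF(\xi)$ for every memory $\bF$.
\item $V(\xi)\,\cj hy=V(\xi[\tilde h,\tilde b])\,y$ for all $h\in G$ and $y\in\cH$, where $b=\partial y$.
\item If $y,y'\in\cH$ have the same type, then $V(\xi)\,y=V(\xi')\,y'$ for some $\xi'\in\tG$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $w=\sy{a_1}{b_1}\cdots\sy{a_p}{b_p}$ be a word with $p\le N_0$. Choose distinct indices $i_1,\ldots,i_p\ge1$, and an $(a_j,b_j)$-state $x_j$ of $E_{i_j}$ for each $j$. Let $V(w)$ be the product of $x_1\cdots x_p$ and all the unused cells. The unused cells are central, and they include $E_0$ and at least one other. By Lemma~\ref{cells}(iii), any $x_j$ may be exchanged for an arbitrary $(a_j,b_j)$-state of an unused cell other than $E_0$, which frees $E_{i_j}$. Any two sets of choices are connected by such exchanges, so $V(w)$ is well defined.

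We check that $V$ respects the defining relations of $\cA$. A cell is both a $(1,b)$-state and an $(a,1)$-state of itself. So letters $\sy1b$ and $\sy a1$ may be deleted without changing $V(w)$, which deals with \eqref{A0}. By Lemma~\ref{cells}(i), the conjugate by $h$ of an $(a,b)$-state of a cell is a $(\cj ha,\cj hb)$-state of the same cell. Hence \eqref{braid} for symbols follows from \eqref{braid} in $\cH$.

For \eqref{A1}, let $E_i=uv$ and $E_j=u'v'$ with $\partial u=\partial u'=b$. Since $\partial(vu')=1$,
$$E_0\cdot\cj a{(\cj{a'}u\,v)}\cdot\cj au'\,v'=E_0\,\cj{aa'}u\;\cj a{(vu')}\,v'=E_0\cdot\cj{aa'}u\,v\cdot E_j,$$
as required. For \eqref{A2}, let instead $\partial u=b$ and $\partial u'=b'$. By \eqref{braid},
$$\cj au\,v\cdot\cj b{(\cj au'\,v')}=\cj au\;\cj au'\,v'\;v=\cj a{(uu')}\,v'v.$$
This is an $(a,bb')$-state of the cell $E_iE_j=(uu')(v'v)$. By Lemma~\ref{cells}(iii), we may exchange it for an $(a,bb')$-state of an unused cell, which frees both $E_i$ and $E_j$. This proves \eqref{A2}.

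Thus $V(w)=V(w')$ whenever $w\sim_{N_0}w'$. By Proposition~\ref{width}, we may define $V(\xi)=V(w)$, where $w$ is any word of length at most $2k$ with $\td w=\xi$. Statement (i) is clear, and (ii) follows by applying Lemma~\ref{cells}(iii) to each letter.

Take $w$ of length $k$ with $\td w=\xi$. By parts (ii) and (iv) of Lemma~\ref{cells},
$$V(w\sy hb)\,y=V(w)\,\cj hy\quad\text{if }\partial y=b,\qquad\quad V(w\sy ab)\,H(1,b)=V(w)\,H(a,b).$$
The first identity is (iii). Applying the second identity, then \eqref{swap}, and then the second identity again, we get
$$V(\xi)\,H(a,b)=V(\xi[\tilde a,\tilde b])\,H(1,1).$$
So, at the cost of changing $\xi$, the letter which follows $V(\xi)$ may be replaced by any letter of the same kind. By \eqref{braid}, a conjugate of any letter of $y$ can be moved to the front, replaced, and moved back. This proves (iv).
\end{proof}

\begin{lem}\label{make}
There is an absolute constant $N_2$ with the following property. If $u_1,\ldots,u_{N_2}\in\cH$ and each $\partial u_j$ lies in a large class, then $\cj{h_1}u_1\cdots\cj{h_{N_2}}u_{N_2}$ is the product of a memory for some $h_j\in G$.
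\end{lem}

\begin{proof}
It suffices to make one cell out of $2t_0(t_0+2)$ of the $u_j$. For any $b\in G$, we can conjugate $2t_0$ consecutive $u_j$ so that their product is $uv$, with $\partial u=b$ and $\partial v=b^{-1}$. The group $G$ is generated by two elements. Taking these in turn as $b$, we obtain central elements $e_1,e_2$. Taking $b$ in a large class $C$, we obtain further central elements $f_j=u_j'v_j'$ for $1\le j\le t_0$, with $\partial u_j'\in C$. We claim that $E=e_1e_2f_1\cdots f_{t_0}$ is a cell.

If $\partial y=1$, then the calculation in Lemma~\ref{cells}(i) shows that $e_1e_2\,\cj hy=e_1e_2\,y$ when $h$ is one of the two generators. The same then holds for all $h$. So we may conjugate the $f_j$ independently without changing $E$. Since $C^{t_0}=G$, we can thereby give $\partial(u_1'\cdots u_{t_0}')$ any value. As the $f_j$ are central,
$$E=(u_1'\cdots u_{t_0}')(v_{t_0}'\cdots v_1'e_1e_2),$$
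which is the required factorization.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{Giant}]
Give each letter $H$ weight $2$, and give $P_i$ weight $\epsilon(C_i)$. Working from left to right, divide the $g+r$ positions in the word $[\rho]$ into consecutive \emph{segments}, each of weight in $[4,6)$, and a remainder of weight less than $4$. Group the segments into $p$ consecutive \emph{batches} of $N_1+N_2$ segments each, leaving over fewer than $N_1+N_2$ segments. If $K_0$ is large, then $p\ge3$ and $p\ge c\kappa$.

\smallskip
(A) We first construct the orbits. By Lemma~\ref{make}, there are memories $\bF$ and $\bF'$ whose types are those of the last $N_2$ segments of the first and second batch respectively. Fix $y_0\in\cH$ such that $\bF\bF'y_0$ has full type, and put
$$S(\xi)=V_\bF(\xi)\,\bF'y_0=V_{\bF'}(\xi)\,\bF y_0\qquad(\xi\in\tG).$$
The two expressions agree by Proposition~\ref{memory}(ii).

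We claim that $S(\xi z)=S(\xi)$ for $z\in Z_i$. At least one of $\bF'y_0$ and $\bF y_0$ has a letter $P_i$, and so can be written as $P_i(x)\,y$. By the definition of $Z_i$, we have $z=[\tilde h,\tilde x]$ for some $h$ centralizing $x$. The claim now follows from Proposition~\ref{memory}(iii), applied to $P_i(x)$.

So $S(\xi)$ depends only on $\xi Z_\bC$. By Proposition~\ref{memory}(i), it follows that exactly one of the elements $S(\xi)$ has any given image under $\td$. For each $z\in Z/Z_\bC$, write the one with image $z$ as $[\rho_z]$, with $\rho_z\in\Omega$. Since $[\rho_z]$ has a cell as a factor, $\rho_z$ is surjective. We shall show that the orbits of the $\rho_z$ have the required property.

\smallskip
(B) Let $\rho\in\Omega$, and suppose that in some batch other than the first two, the product of the letters of $[\rho]$ has a memory $\bE$ as a factor. Then $[\rho]=\bE y=V_\bE(1)\,y$, where $y$ has the same type as $\bF'y'$ for some $y'$. We use Proposition~\ref{memory}(iv) first for $\bE$ and then for $\bF'$, and obtain
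$$[\rho]=V_\bE(\xi)\,\bF'y'=V_{\bF'}(1)\cdot V_\bE(\xi)\,y'=V_{\bF'}(\xi')\,\bF y_0=S(\xi').$$
By Lemma~\ref{orbit}, $\rho$ lies in the orbit of $\rho_z$, where $z$ is its lifting invariant.

\smallskip
(C) It remains to estimate how often the hypothesis of (B) fails. Choose all the entries independently and uniformly, without the condition $\rho(\beta)=1$. By Lemma~\ref{uniform}, the segments give independent almost balanced elements of $\cH$.

Write the product over one batch as $Uu_1\cdots u_{N_2}$, where $U$ is the product of its first $N_1$ segments. By Proposition~\ref{inputs}(i), every $\partial u_j$ lies in a large class, except with probability at most $2N_2\Lambda^{-c_2}$. Condition on such values of the $u_j$. By Lemma~\ref{make} and Theorem~\ref{transport}, the law of $Uu_1\cdots u_{N_2}$ is then within $N_2\Lambda^{-c_3}$ of the law of $U\bE$, for some memory $\bE$. Hence the batch has a memory as a factor, except with probability at most $\Lambda^{-c}$. The batches are independent, so the hypothesis of (B) fails with probability at most $\Lambda^{-c(p-2)}$.

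Given all entries outside the first segment, the probability that $\rho(\beta)=1$ lies between $1/(2|G|)$ and $2/|G|$. So conditioning on $\rho(\beta)=1$ multiplies the probability of failure by at most $4$. Finally, $4\Lambda^{-c(p-2)}\le\Lambda^{-\kappa/K_0}$ if $K_0$ is large enough.
\end{proof}

\begin{rem}
If $r=0$, we may take $y_0$ to end with $H(1,1)$. Each of the orbits above then contains a homomorphism which kills $x_g$. An epimorphism with characteristic kernel cannot do so, since automorphisms of the surface group carry $x_g$ to every standard generator. So the examples of \cite{FL} lie outside these orbits, and in every genus the exceptional set in Theorem~\ref{Giant} contains epimorphisms for infinitely many simple groups $G$.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{Main}]
Put $\nu=2g+r$, so that $\nu\ge-\chi(\Gamma)\ge K$. We take $K=40(K_0/c_0+3)$, and we may assume that $K_0\ge4$.

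We first show that for large $\ell$ there is a class $D_i$ of elements of order dividing $a_i$ with $|D_i|\ge|G|^{1/40}$. The group $\cG^F$ contains $\SL_m(q)$ for some $m\ge\ell/2$. Let $p$ be a prime divisor of $a_i$, and take an even permutation matrix of order $p$ with fewer than $2p$ fixed points. Its centralizer in the matrix algebra has dimension at most $m^2/2+2p^2$, so it has at least $q^{m^2/3}$ conjugates in $\SL_m(q)$. Its image in $G$ has at least $q^{\ell^2/12}/(\ell+1)$ conjugates. This is enough, because $|G|\le q^{3\ell^2}$.

By \eqref{LT}, the weight of $(g,(D_i))$ is at least $c_0\nu/40\ge4$. Lemma~\ref{uniform} therefore gives
$$|\Hom(\Gamma,G)|\ge\tfrac12|G|^{2g-1}\prod_i|D_i|\ge\tfrac12|G|^{\nu/40-1}\ge\tfrac12|G|^{K_0/c_0+2}.$$
On the other hand, if $(g,\bC)$ has weight less than $K_0$, then by \eqref{LT},
$$|\Omega_g(\bC)|\le|G|^{2g}\prod_i|C_i|\le|G|^{K_0/c_0}.$$
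The group $G$ has at most $27.2\,q^\ell$ classes \cite{FG}, so for large $\ell$ there are at most $|G|$ tuples $\bC$. Those of weight less than $K_0$ thus account for a proportion at most $2/|G|$ of $\Hom(\Gamma,G)$. To each of the others we apply Theorem~\ref{Giant}, noting that $\Lambda\ge\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Theta}]
Since $Z=1$, Theorem~\ref{Main} shows that the required probability differs by $o(1)$ from the probability that the two homomorphisms have the same local classes. In the preceding proof, the tuples $\bC$ of weight less than $K_0$ are negligible both in $|\Hom(\Gamma,G)|$ and in $\sum_\bC|G|^{2g-1}\prod_i|C_i|$. For the others, Lemma~\ref{uniform} gives
$$|\Omega_g(\bC)|=(1+o(1))|G|^{2g-1}\prod_i|C_i|.$$
So, up to $o(1)$ in total variation, the local classes of a random homomorphism are independent, and $C_i$ occurs with probability proportional to $|C_i|$.

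Fix $a=a_i$. A semisimple class of $\GL_n(q)$ contained in $\SL_n(q)$ does not split. The classes of solutions of $x^a=1$ in $\SL_n(q)$ therefore correspond, through eigenvalue multiplicities, to the nonnegative vectors $(m_j)$ in the definition of $\theta_{a,q,n}$. As in \cite[\S4]{LTT}, the centralizer in $\GL_n(q)$ has order
$$q^{n^2/a}\;q^{\sum_j(m_j-n/a)^2}\prod_{O}\prod_{k=1}^{m_O}\bigl(1-q^{-k|O|}\bigr),$$
where $O$ runs over the orbits of multiplication by $q$ on $\Z/a\Z$, and $m_O$ is the common value of $m_j$ on $O$. The double product lies between two positive constants, and it tends to a limit as $\min_jm_j\to\infty$. By dominated convergence along each residue class of $n$ modulo $2a$,
$$\frac{\sum_C|C|^2}{\bigl(\sum_C|C|\bigr)^2}=\frac{\theta_{a,q,n}(2z)}{\theta_{a,q,n}(z)^2}+o(1),$$
where $C$ runs over these classes. Taking the product over $i$ completes the proof.
\end{proof}

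\end{document}
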